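\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Col}{\mathcal{C}}

\begin{document}

\title{Quadratic crossing numbers for quotients of affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. We show that under any continuous map from a finite quotient of a sufficiently thick $n$-dimensional affine building to $\R^{2n}$, a fixed positive fraction of all pairs of $n$-simplices cross. This gives complexes of bounded degree with quadratic crossing number in every dimension. For skeleta of such quotients we prove the analogous statement on $r$-fold intersections, for every prime power $r$.

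\section{Introduction}

Every $n$-dimensional simplicial complex embeds in $\R^{2n+1}$, and van Kampen and Flores found complexes that do not embed in $\R^{2n}$. We study the strongest quantitative form of this failure.

\begin{definition}
Let $X$ be a finite pure $n$-dimensional simplicial complex, and let $X^{(n)}$ be its set of $n$-simplices. We say that $X$ has the \emph{$c$-crossing property} if for every continuous map $f:X\to\R^{2n}$,
$$\left|\left\{\{\sigma,\tau\}\subseteq X^{(n)} : \sigma\cap\tau=\emptyset,\ f(\sigma)\cap f(\tau)\neq\emptyset\right\}\right|\geq c\,|X^{(n)}|^2 .$$
\end{definition}

This is the counterpart, in dimension $2n$, of Gromov's topological overlapping property \cite{Grom}, which concerns maps to $\R^n$. In both settings the basic question is whether arbitrarily large complexes of bounded degree can have the property with a fixed $c>0$. To our knowledge both questions go back to Gromov.

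For overlapping the answer is yes. Kaufman, Kazhdan and Lubotzky \cite{KKL} proved it for $2$-skeleta of Ramanujan complexes, Oppenheim \cite{Opp15} treated $2$-skeleta of quotients of other affine buildings, and Evra and Kaufman \cite{EK} covered all dimensions. These works use proper skeleta of the quotients.

For crossings, expander graphs settle the case $n=1$ (see \cite{Wild}). In higher dimensions, Wagner and Wild \cite{WW} proved the crossing property for sufficiently thick \emph{spherical} buildings, whose degrees are unbounded. Their method requires coboundary expansion of the join $X*X$. This is not known to follow from coboundary expansion of $X$, which behaves badly under joins \cite{Wild}. So the recent construction of bounded degree coboundary expanders \cite{OAI} does not by itself answer the question. We know of no earlier bounded degree examples for any $n\geq2$. A recent discussion of crossing numbers of complexes can be found in \cite{HNS}.

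Our main result is that the quotients of affine buildings are such examples, in their own dimension. Below, affine buildings are irreducible, and \emph{thickness at least $t$} means that each simplex of codimension one lies in at least $t$ chambers. A \emph{finite quotient} of a building is a finite simplicial complex that it covers simplicially.

\begin{theorem}\label{main}
For every $n\geq2$ there are $t_0$ and $c>0$, depending only on $n$, such that every finite quotient of an $n$-dimensional affine building of thickness at least $t_0$ has the $c$-crossing property.
\end{theorem}

The Ramanujan complexes of \cite{LSV} give infinitely many finite quotients of a single building of type $\widetilde{A}_n$, whose thickness can be chosen as large as we like. Hence:

\begin{corollary}
For every $n\geq2$ there are $c>0$ and an infinite family of $n$-dimensional complexes of uniformly bounded degree with the $c$-crossing property.
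\end{corollary}

Theorem \ref{main} comes from a criterion that involves only connectivity and the links. The terms in it are defined in Sections \ref{background} and \ref{expansion}.

\begin{theorem}\label{criterion}
For every $n\geq1$ and $0<\beta\leq1$ there are $\gamma,c>0$ with the following property. Let $X$ be an $n$-dimensional weighted partite complex such that:
\begin{enumerate}
\item $X$ has $(1-\gamma)$-local spectral expansion.
\item For all nonempty $\sigma,\tau\in X$ and all $-1\leq k<\dim(X_\sigma*X_\tau)$, we have $\epsilon_k(X_\sigma*X_\tau;\Q/\Z)\geq\beta$.
\end{enumerate}
Then for every continuous $f:X\to\R^{2n}$, two independent random chambers $x,y$ satisfy $\Pr(f(x)\cap f(y)\neq\emptyset)\geq c$.
\end{theorem}

The same tools give a bounded degree, positive fraction form of the generalized van Kampen--Flores theorem \cite{Vol}. We write $X^{\leq d}$ for the $d$-skeleton of $X$. A \emph{random $d$-simplex} is a uniformly chosen $d$-face of a uniformly chosen chamber.

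\begin{theorem}\label{rfold}
Let $r$ be a prime power, and let $d,m,n$ be positive integers with
$$(r-1)m\leq rd,\qquad n>(r-1)(m+2),\qquad n\geq d .$$
There are $t_0$ and $c>0$, depending only on $n$ and $r$, such that the following holds. Let $X$ be a finite quotient of an $n$-dimensional affine building of thickness at least $t_0$, and let $f:X^{\leq d}\to\R^m$ be continuous. Then, with probability at least $c$, independent random $d$-simplices $\sigma_1,\dots,\sigma_r$ are pairwise disjoint and satisfy $f(\sigma_1)\cap\dots\cap f(\sigma_r)\neq\emptyset$.
\end{theorem}

For a fixed building, each $d$-simplex has probability $O(1/|X^{(d)}|)$, so the theorem produces $\Omega(|X^{(d)}|^r)$ such tuples.

\begin{remark}
The condition $(r-1)m\leq rd$ is necessary, by general position. The prime power condition is needed too. If $r$ is not a prime power and $k\geq2$, then every $k(r-1)$-dimensional complex maps to $\R^{kr}$ so that no $r$ pairwise disjoint simplices have a common image point \cite{AMSW}. On the other hand, we do not know whether large thickness is needed, or whether Theorem \ref{rfold} holds with $n=d$ when $r\geq3$.
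\end{remark}

The proof of Theorem \ref{criterion} uses no coboundary expansion of $X*X$. Suppose that a map has few crossings. We delete the crossing pairs from $X*X$, and then prune until each surviving simplex keeps most of its chambers. The resulting complex $Y'$ maps equivariantly to $S^{2n}$. Two vanishing theorems show that this is impossible. First, the integral homology of $Y'$ relative to a larger complex, in which the involution has a fixed point, vanishes up to degree $2n$. Second, $H_{2n}(Y';\R)=0$. The second fact is what allows us to reach the top dimension.

Several ingredients are borrowed. Quantitative Borsuk--Ulam theorems on joins were applied to crossings in \cite{WW}. The pruning is a higher dimensional version of a familiar procedure for expander graphs \cite{Upf}. The relative vanishing theorem adapts the local minimality argument of \cite{KKL,EK}, in the $L^2$ form given by Dikstein and Dinur \cite{DD}. The real vanishing theorem is Garland's method \cite{Gar}, applied after pruning. Bader and Sauer \cite{BaS} also gain a dimension from real coefficients, by different means, in their work on waists.

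\medskip
\textbf{Structure of this article:} Sections \ref{background} and \ref{expansion} fix the notation and the notions of expansion. Section \ref{pruning} contains the pruning theorem, and Section \ref{vanishing} the two vanishing theorems. Section \ref{obstruction} gives two obstructions to equivariant maps. Theorem \ref{criterion} is proved in Section \ref{crossing}, and Theorems \ref{main} and \ref{rfold} in Section \ref{buildings}. The appendix proves two essentially known propositions in the form that we need.

\section{Background definitions and results}\label{background}

\subsection{Weighted partite complexes}

Complexes contain the empty simplex and, apart from affine buildings, are finite. We write $|s|$ for the number of vertices of a simplex $s$. The maximal simplices of a pure complex are its \emph{chambers}.

A \emph{weighted partite complex} of dimension $N$ is a pure $N$-dimensional complex $Y$ with two further pieces of data:
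\begin{enumerate}
\item A colouring of the vertices by a set $\Col$ of $N+1$ colours, such that every chamber has one vertex of each colour.
\item A probability measure of full support on the chambers.
\end{enumerate}
The letter $x$ denotes a random chamber. For $I\subseteq\Col$, we let $Y(I)$ be the set of simplices with colour set $I$, and $x_I$ the face of $x$ in $Y(I)$. We put $\mu(s)=\Pr(s\subseteq x)$, and write $\Pr(\,\cdot\mid s)$ for conditioning on $s\subseteq x$.

Let $P_I$ be the conditional expectation given $x_I$. It is an orthogonal projection of the space of real functions of $x$, whose norm we denote by $\|\cdot\|_2$. We often view $P_IF$ as a function on $Y(I)$.

\subsection{Links and joins}

The \emph{link} of $s\in Y$ is $Y_s=\{t: t\cap s=\emptyset,\ t\cup s\in Y\}$, weighted by $\Pr(\,\cdot\mid s)$. The link of a chamber is $\{\emptyset\}$.

The \emph{join} $Y*K$ has as simplices the disjoint unions $(\sigma,\tau)$ with $\sigma\in Y$ and $\tau\in K$. It carries the disjoint union of the two colour sets and the product measure. As weighted complexes,
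$$(Y*K)_{(\sigma,\tau)}=Y_\sigma*K_\tau .$$
We write $X^{*r}$ for the join of $r$ copies of $X$.

\subsection{Buildings}\label{buildingfacts}

Our reference is \cite{AB}. Buildings and their quotients carry the uniform measure on chambers. A building is \emph{regular} if the number of chambers containing a simplex of codimension one depends only on its type. A join of regular spherical buildings is a regular spherical building, and its Weyl group is the product of the Weyl groups.

Consider a locally finite affine building of dimension $n\geq2$ and thickness at least $t\geq3$. We need two facts about it.
\begin{enumerate}
\item[(B1)] The link of a nonempty simplex, other than a chamber, is a finite regular spherical building. Its Weyl group has order at most a constant $w_n$.
\item[(B2)] On each $1$-dimensional link, the simple random walk has second largest eigenvalue at most $\sqrt{3/(t-1)}$.
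\end{enumerate}
For the regularity in (B1), note that the residues of rank two are finite thick generalized polygons. These are regular, and regularity propagates along galleries. For (B2), each $1$-dimensional link is a generalized $2$-, $3$-, $4$- or $6$-gon with parameters $a,b\geq t-1$. By \cite{FH}, the square of its second eigenvalue is at most $(a+b+\sqrt{ab})/((a+1)(b+1))$.

\section{Notions of expansion}\label{expansion}

\subsection{Coboundary expansion}

Let $A$ be an abelian group. We denote by $C^k(Y;A)$ the alternating $k$-cochains, with $C^{-1}=A$ and $C^{-2}=0$, and by $d$ the differential. The norm of a cochain is the weight of its support:
$$\|\phi\|=\sum_{s\in Y^{(k)},\ \phi(s)\neq0}\mu(s).$$

\begin{definition}
For $-1\leq k<\dim Y$, we write $\epsilon_k(Y;A)\geq\beta$ if for every $\phi\in C^k(Y;A)$ there is $\psi\in C^{k-1}(Y;A)$ with $\beta\|\phi-d\psi\|\leq\|d\phi\|$.
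\end{definition}

The next proposition follows from the cone method of \cite{Grom,LMM}. It is proved in the appendix.

\begin{proposition}\label{cones}
Let $L$ be a finite regular spherical building with Weyl group $W$, and let $K$ be any weighted partite complex, possibly $\{\emptyset\}$. Put $N=\dim(L*K)$. Then for every abelian group $A$ and every $-1\leq k<\dim L$,
$$\epsilon_k(L*K;A)\geq\left(2^{N+1}|W|\right)^{-1}.$$
\end{proposition}

\subsection{Local spectral expansion}

The $1$-skeleton of a weighted complex is a graph with edge weights $\mu$, and so it carries a reversible random walk. The following notion is taken from \cite{Opp15,Opp18}.

\begin{definition}
A weighted complex $X$ has \emph{$(1-\gamma)$-local spectral expansion} if its links of positive dimension, including $X$ itself, are connected, and the random walk on each $1$-dimensional link has second largest eigenvalue at most $\gamma$.
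\end{definition}

We use this condition through the following variant of a notion from \cite{GLL}.

\begin{definition}
A weighted partite complex is a \emph{$\lambda$-product} if, in operator norm,
$$\|P_IP_J-P_{I\cap J}\|\leq\lambda\qquad\text{for all }I,J\subseteq\Col .$$
\end{definition}

The next proposition is also proved in the appendix.

\begin{proposition}\label{product}
If an $n$-dimensional weighted partite complex $X$ has $(1-\gamma)$-local spectral expansion with $0\leq\gamma\leq1/(2n)$, then $X^{*r}$ is a $2rn^3\gamma$-product.
\end{proposition}

\section{Robust subcomplexes}\label{pruning}

\begin{definition}
Let $0<\eta<1$. A subcomplex $Y'\subseteq Y$ with $\emptyset\in Y'$ is \emph{$\eta$-robust} if
$$\Pr(x\notin Y'\mid s)\leq\eta\qquad\text{for every }s\in Y'.$$
\end{definition}

Every simplex of a robust subcomplex lies in a chamber of $Y$ that belongs to the subcomplex. A union of $\eta$-robust subcomplexes is $\eta$-robust.

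\begin{theorem}\label{prune}
For every $N$ and $0<\eta<1$ there is $0<\varepsilon=\varepsilon(N,\eta)\leq\eta$ with the following property. Let $Y$ be an $N$-dimensional $\varepsilon$-product, and let $B$ be a set of chambers with $\Pr(x\in B)\leq\varepsilon$. Then $Y$ has an $\eta$-robust subcomplex $Y'$ that contains no member of $B$. It can be chosen invariant under all simplicial automorphisms of $Y$ that preserve $B$ and the measure.
\end{theorem}

\begin{proof}
It is enough to find one such subcomplex, since the union of all of them is then invariant. Put
$$M=2^{N+1},\qquad \eta_j=\eta\,(2M)^{j-N-1}\quad(0\leq j\leq N+1),\qquad \theta=\frac{\eta_0}{2M}.$$

Start with $Y_0=Y\setminus B$. Call $s\in Y_t$ \emph{damaged} at time $t$ if $\Pr(x\notin Y_t\mid s)>\eta_{|s|}$. A chamber of $Y_t$ is never damaged. As long as there is a damaged simplex, choose one that is minimal under inclusion and call it $s_t$. Obtain $Y_{t+1}$ by deleting all simplices that contain $s_t$. If $\emptyset$ is never chosen, the process ends with the required subcomplex.

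Let $R^t=B\cup\{s_0,\dots,s_{t-1}\}$, and let $R$ be the final value of this set. A chamber lies outside $Y_t$ exactly when it has a face in $R^t$. Put
$$a_I=\Pr(x_I\in R),\qquad a=\sum_{I\subseteq\Col}a_I .$$
Then $a_{\Col}\leq\varepsilon$, and we must show that $a_\emptyset=0$.

Fix $I\neq\Col$, and let $s=s_t$ have colour set $I$. No face of $s$ is in $R^t$. Since $s$ is damaged, there is a set $J\not\subseteq I$ with
\begin{equation}\label{witness}
\Pr(x_J\in R^t\mid s)>\eta_{|I|}/M .
\end{equation}
For each $J$, we bound the total weight of the chosen simplices of colour set $I$ that satisfy \eqref{witness} at the time they are chosen.

\textbf{Case 1:} $J\supsetneq I$. Each such $s$ has $\Pr(x_J\in R\mid s)>\theta$. By Markov's inequality their total weight is at most $a_J/\theta$.

\textbf{Case 2:} $K=I\cap J$ is a proper subset of $I$. For $u\in Y(K)$, the sets
$$R^t_u=\{y\in R^t\cap Y(J):u\subseteq y\}$$
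increase with $t$. Let $E_u$ be the largest of them that satisfies $\Pr(x_J\in R^t_u\mid u)\leq\eta_{|K|}$, or the empty set if none does. Let $F$ be the indicator function of the event $x_J\in\bigcup_uE_u$. Then
$$P_JF=F,\qquad\|F\|_2^2\leq a_J,\qquad P_KF\leq\eta_{|K|}\leq\frac{\eta_{|I|}}{2M}.$$
Suppose that $s=s_t$ satisfies \eqref{witness}, and let $u$ be its face in $Y(K)$. By the minimality of $s$, the simplex $u$ is not damaged at time $t$. Therefore $R^t_u\subseteq E_u$, and \eqref{witness} gives $P_IF(s)>\eta_{|I|}/M$. It follows that
$$\big((P_IP_J-P_K)F\big)(s)>\theta .$$
By Chebyshev's inequality, the total weight of these $s$ is at most $\varepsilon^2a_J/\theta^2$.

Summing over $J$, we obtain
$$a_I\leq\theta^{-1}\sum_{J\supsetneq I}a_J+\theta^{-2}\varepsilon^2a\qquad(I\neq\Col).$$
Downward induction on $|I|$ now gives $a\leq C(\varepsilon+\varepsilon^2a)$, where $C$ depends only on $N$ and $\eta$. Choose $\varepsilon\leq\eta$ with $2C\varepsilon<1$. Then $a\leq2C\varepsilon<1$. Since $a_\emptyset$ is either $0$ or $1$, it is $0$.
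\end{proof}

\section{Vanishing theorems}\label{vanishing}

\subsection{Real coefficients}

\begin{theorem}\label{garland}
Let $Y$ be a $\lambda$-product of dimension $N\geq2$, and let $Y'$ be an $\eta$-robust subcomplex. If
$$\lambda':=\frac{\lambda+2\eta}{1-\eta}<\frac1N,$$
then $H_{N-1}(Y';\R)=0$.
\end{theorem}

\begin{proof}
We first bound correlations in the $1$-dimensional links of $Y'$. Let $u\in Y'$ have colour set $K=\Col\setminus\{i,j\}$, where $i\neq j$. Write $\E_u$ for expectation given $u\subseteq x$, and $\chi$ for the indicator of $x\in Y'$. Let $f$ and $h$ be functions on the vertices of $Y'_u$ of colours $i$ and $j$ respectively. Extend them by zero to $Y_u$, and assume that $\E_u[\chi f]=\E_u[\chi h]=0$.

Robustness at the simplices $u\cup\{v\}$ gives $\E_u[(1-\chi)f^2]\leq\eta\,\E_u[f^2]$. Hence
$$|\E_uf|=|\E_u[(1-\chi)f]|\leq\sqrt{\eta\,\E_u[f^2]},\qquad \E_u[f^2]\leq\frac{\E_u[\chi f^2]}{1-\eta},$$
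and the same holds for $h$. Apply the bound on $P_{K\cup\{i\}}P_{K\cup\{j\}}-P_K$ to functions supported on the chambers that contain $u$. This gives
$$|\E_u[fh]-\E_uf\,\E_uh|\leq\lambda\sqrt{\E_u[f^2]\,\E_u[h^2]}.$$
Bounding $\E_u[(1-\chi)fh]$ by the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{corr}
|\E_u[\chi fh]|\leq(\lambda+2\eta)\sqrt{\E_u[f^2]\,\E_u[h^2]}\leq\lambda'\sqrt{\E_u[\chi f^2]\,\E_u[\chi h^2]} .
\end{equation}

For the rest of the proof, inner products, norms and conditional expectations refer to the measure restricted to the chambers of $Y'$. Number the colours $0,\dots,N$ and orient simplices accordingly. Identify $\phi\in C^{N-1}(Y';\R)$ with the tuple of functions
$$g_i(x)=(-1)^i\phi(x_{\Col\setminus\{i\}}),\qquad 0\leq i\leq N .$$
Then $d\phi=\sum_ig_i$. The coboundaries are spanned by the tuples in which $g_i=-g_j$ is an arbitrary function of $x_{\Col\setminus\{i,j\}}$ and all other entries are zero.

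Let $\phi$ be a cocycle that is orthogonal to the coboundaries, for the inner product $\sum_i\langle g_i,g_i'\rangle$. Fix $i\neq j$, and let $Q$ be the conditional expectation given $x_{\Col\setminus\{i,j\}}$. Orthogonality says that $Qg_i=Qg_j$. Applying \eqref{corr} in each link and then the Cauchy--Schwarz inequality, we get
$$\langle g_i,g_j\rangle=\|Qg_i\|_2^2+\langle g_i-Qg_i,\,g_j-Qg_j\rangle\geq-\lambda'\|g_i\|_2\|g_j\|_2 .$$
Therefore
$$0=\Big\|\sum_ig_i\Big\|_2^2\geq(1-N\lambda')\sum_i\|g_i\|_2^2,$$
and so $\phi=0$. Thus $H^{N-1}(Y';\R)=0$, and the theorem follows by duality.
\end{proof}

\subsection{Arbitrary coefficients}

In the next theorem, expansion is required only at the simplices of $Z\setminus Y'$, and only for their links in the ambient complex $Y$. Both points will be used.

\begin{theorem}\label{relative}
For every $N$ and $0<\beta\leq1$ there is $0<\eta_*=\eta_*(N,\beta)<1$ with the following property. Let $Y$ be an $N$-dimensional $\eta_*$-product, and let $Y'\subseteq Z$ be $\eta_*$-robust subcomplexes of $Y$. Let $A$ be an abelian group and $0\leq k<N$. Assume that
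$$\epsilon_{k-|s|}(Y_s;A)\geq\beta\qquad\text{for every }s\in Z\setminus Y'\text{ with }|s|\leq k+1 .$$
Then $H^k(Z,Y';A)=0$.
\end{theorem}

\begin{proof}
Write $\eta=\eta_*$ and $M=2^{N+1}$. Let $\phi\in C^k(Z,Y';A)$ be a cocycle, extended by zero to $Y$, whose norm $w=\|\phi\|$ is minimal in its relative cohomology class. A minimum exists because the norm takes finitely many values. We will show that $w=0$.

For $|J|=k+1$, let $F_J$ be the indicator function of the event $\phi(x_J)\neq0$. For $|I|\leq k+1$, put
$$p_I=\sum_{J\supseteq I,\ |J|=k+1}P_IF_J .$$
Then $w=\sum_J\|F_J\|_2^2$ and $\E[p_I]\leq w$. For $s\in Y(I)$, order the vertices of $s$ and define the localization $\phi_s\in C^{k-|s|}(Y_s;A)$ by $\phi_s(t)=\phi(st)$. Its norm in $Y_s$ is $p_I(s)$.

\textbf{Step 1.} We claim that, pointwise on $Y(I)$,
\begin{equation}\label{pointwise}
\beta\,p_I\leq M\eta+\sum_{i\in I}\ \sum_{\substack{|J|=k+1\\ J\cap I=I\setminus\{i\}}}P_IF_J .
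\end{equation}
If $s\notin Z$, then $p_I(s)=0$. If $s\in Y'$, then $p_I(s)\leq M\eta$, because $F_J(x)=1$ implies $x\notin Y'$. So assume that $s\in Z\setminus Y'$.

Given $\psi\in C^{k-|s|-1}(Y_s;A)$, define a cochain $\widehat\psi$ on $Z$ as follows. Put $\widehat\psi(st)=(-1)^{|s|}\psi(t)$ whenever $s\cup t\in Z$, and let $\widehat\psi$ vanish on simplices that do not contain $s$. Since $s\notin Y'$, this is a cochain of the pair $(Z,Y')$. Its differential in $Z$ vanishes on simplices that do not contain $s$, and equals $d\psi(t)$ on $st\in Z$. The minimality of $\phi$ therefore gives
$$\|\phi_s\|\leq\|(\phi_s-d\psi)|_{Z_s}\|\leq\|\phi_s-d\psi\| .$$
As $\psi$ is arbitrary, the expansion of $Y_s$ yields $\beta\|\phi_s\|\leq\|d\phi_s\|$, where the differential is taken in $Y_s$.

Now let $t\in Y_s$ with $|t|=k+2-|s|$. If $s\cup t\in Z$, then
$$0=d\phi(st)=\sum_{v\in s}\pm\phi\big((s\setminus\{v\})t\big)+(-1)^{|s|}d\phi_s(t).$$
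So $d\phi_s(t)\neq0$ implies that either $s\cup t\notin Z$, or $\phi((s\setminus\{v\})t)\neq0$ for some $v\in s$. For each colour set of $t$, the first event has probability at most $\eta$ given $s$, since $Z$ is robust. Summing over the colour sets of $t$ proves \eqref{pointwise}.

\textbf{Step 2.} If $J\cap I=I\setminus\{i\}$, then $P_IF_J=P_IP_JF_J$ is within $\eta\sqrt w$ of $P_{I\setminus\{i\}}F_J$ in $L^2$. The sum of the functions $P_{I\setminus\{i\}}F_J$ over these $J$ lies between $0$ and $p_{I\setminus\{i\}}$. Multiplying \eqref{pointwise} by $p_I$ and taking expectations, we find
$$\beta\|p_I\|_2^2\leq M\eta w+\|p_I\|_2\sum_{i\in I}\left(\|p_{I\setminus\{i\}}\|_2+M\eta\sqrt w\right).$$
Consequently
$$\|p_I\|_2\leq\sqrt{M\eta w/\beta}+\beta^{-1}\sum_{i\in I}\left(\|p_{I\setminus\{i\}}\|_2+M\eta\sqrt w\right).$$
Induction on $|I|$, starting with $I=\emptyset$, gives $\|p_I\|_2\leq C\sqrt{\eta w}$, where $C$ depends only on $N$ and $\beta$. For $|I|=k+1$ we have $p_I=F_I$. Hence $w\leq MC^2\eta w$, and any choice of $\eta_*<1/(MC^2)$ forces $w=0$.
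\end{proof}

\section{Obstructions to equivariant maps}\label{obstruction}

The first obstruction combines the two kinds of vanishing. Note that it allows arbitrary torsion in the homology of $Y'$.

\begin{lemma}\label{BU}
Let $n\geq1$. Let $G=\Z/2$ act simplicially on a complex $Z$, and let $Y'$ be an invariant subcomplex. Assume that:
\begin{enumerate}
\item $G$ fixes a point of the geometric realization of $Z$.
\item $H_k(Z,Y';\Z)=0$ for all $k\leq2n$.
\item $H_{2n}(Y';\R)=0$.
\end{enumerate}
Then there is no equivariant map from $Y'$ to $S^{2n}$ with the antipodal action.
\end{lemma}

\begin{proof}
Let $\Z^-$ be the sign module of $G$. For a $G$-space $T$, put
$$H^G_k(T)=H_k(EG\times_GT;\Z^-).$$
Then $H^G_{2n}(\mathrm{pt})=H_{2n}(G;\Z^-)=\Z/2$ and $H^G_{2n}(S^{2n})=H_{2n}(\R P^{2n};\Z^-)=\Z$.

By the first assumption, $H^G_{2n}(Z)\to H^G_{2n}(\mathrm{pt})$ is onto. By the second assumption and the spectral sequence of the Borel construction, $H^G_{2n}(Z,Y')=0$. So $H^G_{2n}(Y')\to H^G_{2n}(Z)$ is onto as well, and the map
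$$H^G_{2n}(Y')\longrightarrow H^G_{2n}(\mathrm{pt})=\Z/2$$
is nonzero.

An equivariant map $Y'\to S^{2n}$ would factor this map through $\Z$. But $H^G_{2n}(Y')\otimes\R$ is a direct summand of $H_{2n}(Y';\R)=0$. Thus $H^G_{2n}(Y')$ is a torsion group, and it has no nonzero homomorphism to $\Z$.
\end{proof}

The second obstruction is the standard Euler class argument (compare \cite{Vol}).

\begin{lemma}\label{euler}
Let $p$ be a prime. Let $G=(\Z/p)^a$ act simplicially on a complex $Y$, fixing a point of its realization. Let $V$ be a real representation of $G$ of dimension $D$, with no nonzero fixed vector. Let $Y''$ be an invariant subcomplex with $H^k(Y,Y'';\F_p)=0$ for all $k\leq D$. Then every equivariant map $Y''\to V$ has a zero.
\end{lemma}

\begin{proof}
We use Borel cohomology with coefficients in $\F_p$. The representation $V$ is a sum of nontrivial irreducible ones. Its Euler class $e\in H^D(BG)$ is therefore a product of nonzero linear forms in a polynomial subring of $H^*(BG)$, and so $e\neq0$.

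The map $H^D(BG)\to H^D_G(Y)$ is injective because $Y$ has a fixed point. The map $H^D_G(Y)\to H^D_G(Y'')$ is injective because $H^D_G(Y,Y'')=0$. Hence the vector bundle with fibre $V$ over $EG\times_GY''$ has nonzero Euler class. An equivariant map without zeros would give it a nowhere vanishing section.
\end{proof}

\section{Crossings from local expansion}\label{crossing}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $Y=X*X$, which has dimension $N=2n+1$, and let $G=\Z/2$ exchange the two factors. Choose $0<\eta<1$ with
$$2\eta\leq\eta_*(N,\beta),\qquad\frac{3\eta}{1-\eta}<\frac1N .$$
Let $c=\varepsilon(N,\eta)\leq\eta$ be the constant of Theorem \ref{prune}. By Proposition \ref{product}, we can choose $\gamma$ so that $Y$ is a $c$-product.

Let $B$ be the set of chambers $(x,y)$ of $Y$ with $f(x)\cap f(y)\neq\emptyset$. Suppose, for a contradiction, that $B$ has probability less than $c$. Theorem \ref{prune} provides a $G$-invariant $\eta$-robust subcomplex $Y'$ that contains no member of $B$.

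\textbf{The equivariant map.} Write the points of $Y$ as $ta\oplus(1-t)b$, with $a,b\in X$ and $0\leq t\leq1$. Define $\Phi:Y\to\R^{2n+1}$ by
$$\Phi\big(ta\oplus(1-t)b\big)=\big(2t-1,\ tf(a)-(1-t)f(b)\big).$$
Exchanging the factors changes the sign of $\Phi$. At a zero of $\Phi$ we have $t=\frac12$ and $f(a)=f(b)$, so every chamber that contains the zero belongs to $B$. Every point of $Y'$ lies in a chamber of $Y'$. Hence $\Phi$ has no zero on $Y'$, and $\Phi/|\Phi|$ is an equivariant map $Y'\to S^{2n}$.

\textbf{The larger complex.} Put
$$X'=\{\sigma\in X:(\sigma,\emptyset)\in Y'\},\qquad Z=X'*X' .$$
Since $Y'$ is $G$-invariant, $Y'\subseteq Z$. If $x\notin X'$, then $(x,y)\notin Y'$ for every $y$. Robustness of $Y'$ at the simplices $(\sigma,\emptyset)$ thus shows that $X'$ is $\eta$-robust in $X$. It follows that $Z$ is $2\eta$-robust in $Y$. We now check the three assumptions of Lemma \ref{BU}.

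\begin{enumerate}
\item For any vertex $v$ of $X'$, the point $\frac12v\oplus\frac12v$ of $Z$ is fixed by $G$.
\item Let $s=(\sigma,\tau)\in Z\setminus Y'$. The simplices $(\sigma,\emptyset)$ and $(\emptyset,\tau)$ belong to $Y'$, so both $\sigma$ and $\tau$ are nonempty. For $k\leq2n$ we have $k-|s|<N-|s|=\dim Y_s$. So the hypothesis on $Y_s=X_\sigma*X_\tau$ applies whenever $|s|\leq k+1$. Theorem \ref{relative} gives
$$\mathrm{Hom}\big(H_k(Z,Y';\Z),\Q/\Z\big)=H^k(Z,Y';\Q/\Z)=0\qquad(0\leq k\leq2n).$$
Hence $H_k(Z,Y';\Z)=0$ for these $k$.
\item By Theorem \ref{garland} and the choice of $\eta$, we have $H_{2n}(Y';\R)=0$.
\end{enumerate}
By Lemma \ref{BU} there is no equivariant map $Y'\to S^{2n}$, which is the desired contradiction.
\end{proof}

\section{Crossings in quotients of affine buildings}\label{buildings}

Let $X$ be a finite quotient of an affine building of dimension $n\geq2$ and thickness at least $t\geq3$. We begin with two observations.

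First, the deck transformations that preserve types form a subgroup of finite index. It corresponds to a finite cover $\pi:\widehat X\to X$ that is partite. All simplices of $X$ have the same number of lifts, so replacing $f$ by $f\circ\pi$ does not change the probability that the images of independent random simplices have a common point. When bounding this probability, we may therefore assume that $X$ is partite. The links of nonempty simplices of $X$ are links of the building. By (B2), $X$ has $(1-\gamma)$-local spectral expansion with $\gamma=\sqrt{3/(t-1)}$.

Second, independent random chambers are rarely incident. Fix a vertex $v$. For each chamber $y\ni v$, the face $y\setminus\{v\}$ lies in at least $t-1$ other chambers. Any given chamber arises in this way from at most $n+1$ chambers $y$. Hence $\Pr(v\in y)\leq(n+1)/(t-1)$, and
\begin{equation}\label{incident}
\Pr(x\cap y\neq\emptyset)\leq\frac{(n+1)^2}{t-1}.
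\end{equation}
This holds whether or not $X$ is partite.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma,\tau$ be nonempty simplices. By (B1), the join $X_\sigma*X_\tau$ is either $\{\emptyset\}$ or a finite regular spherical building whose Weyl group has order at most $w_n^2$. By Proposition \ref{cones}, the second hypothesis of Theorem \ref{criterion} holds with $\beta=(2^{2n+2}w_n^2)^{-1}$. The first hypothesis holds once $t$ is large in terms of $n$. Therefore
$$\Pr(f(x)\cap f(y)\neq\emptyset)\geq c_0,$$
where $c_0>0$ depends only on $n$.

Take $t_0$ so large that the right side of \eqref{incident} is at most $c_0/2$. Then at least $\frac{c_0}{2}|X^{(n)}|^2$ ordered pairs of disjoint chambers have intersecting images. The theorem follows with $c=c_0/4$.
\end{proof}

For Theorem \ref{rfold} we use the device of adding the distance to the skeleton as an extra coordinate, which is due to Gromov \cite{Grom} and to Blagojevi\'c, Frick and Ziegler \cite{BFZ}.

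\begin{proof}[Proof of Theorem \ref{rfold}]
Write $r=p^a$, and let $G=(\Z/p)^a$ permute the factors of $Y=X^{*r}$ simply transitively. Put
$$N=r(n+1)-1,\qquad D=(r-1)(m+2)<n,\qquad\beta=(2^{N+1}w_n)^{-1}.$$
Let $\eta=\eta_*(N,\beta)$ and $\varepsilon=\varepsilon(N,\eta)$. If $t$ is large in terms of $n$ and $r$, then $Y$ is an $\varepsilon$-product by Proposition \ref{product}.

Let $B$ be the set of chambers $(x_1,\dots,x_r)$ of $Y$ for which there are $d$-faces $\sigma_i\subseteq x_i$ with $\bigcap_if(\sigma_i)\neq\emptyset$. We claim that $B$ has probability greater than $\varepsilon$. Suppose not. Then Theorem \ref{prune} gives a $G$-invariant $\eta$-robust subcomplex $Y'$ that contains no member of $B$.

Let $0\leq k\leq D$, and let $s\in Y\setminus Y'$ with $|s|\leq k+1$. Some component $\tau$ of $s$ is nonempty. Then $Y_s=X_\tau*K$ for a weighted partite complex $K$, and
$$-1\leq k-|s|<n-|\tau|=\dim X_\tau .$$
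By Proposition \ref{cones}, Theorem \ref{relative} applies with $Z=Y$, and so $H^k(Y,Y';\F_p)=0$. Let $Y''$ be the $D$-skeleton of $Y'$. The exact sequence of the triple gives $H^k(Y,Y'';\F_p)=0$ for all $k\leq D$. Also, $G$ fixes the point $\bigoplus_i\frac1rv$ of $Y$, for any vertex $v$ of $X$.

Extend $f$ continuously to $X$, and let $\rho:X\to\R$ be a continuous function that vanishes exactly on $X^{\leq d}$. Let $V$ be the quotient of $(\R^{m+2})^r$ by its diagonal. It has dimension $D$ and no nonzero $G$-fixed vector. Consider the equivariant map $\Phi:Y''\to V$ given by
$$\Phi\Big(\bigoplus_it_ia_i\Big)=\big(t_i,\ t_if(a_i),\ t_i\rho(a_i)\big)_{i=1}^r\quad\text{modulo the diagonal}.$$
By Lemma \ref{euler}, it has a zero. At this zero all $t_i$ equal $1/r$, all $f(a_i)$ coincide, and all $\rho(a_i)$ coincide.

The zero lies in a simplex with at most
$$D+1=(r-1)m+2r-1<r(d+2)$$
vertices. So some $a_i$ lies in $X^{\leq d}$. Since the values $\rho(a_i)$ coincide, every $a_i$ lies in $X^{\leq d}$. Thus any chamber of $Y'$ that contains the zero belongs to $B$. This contradiction proves the claim.

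It follows that the images of $r$ independent random $d$-simplices have a common point with probability at least $\varepsilon\,2^{-r(n+1)}$. By \eqref{incident}, the probability that two of these simplices share a vertex is at most $r^2(n+1)^2/(t-1)$. For $t$ large, the theorem follows with $c=\varepsilon\,2^{-r(n+1)-1}$.
\end{proof}

\appendix
\section{Proofs of the two expansion estimates}

\begin{proof}[Proof of Proposition \ref{cones}]
Let $\ell=\dim L$. For a chamber $c$ and a simplex $\sigma$ of $L$, let $H(c,\sigma)$ be the intersection of all apartments that contain both. It increases with $\sigma$. It is a convex chamber subcomplex of an apartment, and hence an intersection of roots \cite{AB}. So it is either the whole $\ell$-sphere or contractible, and its reduced homology vanishes in degrees below $\ell$.

By induction on $j=\dim\sigma$, for $-1\leq j<\ell$, we can therefore choose integral $(j+1)$-chains $T_c\sigma$ in $H(c,\sigma)$ with
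$$\partial T_c\sigma=\sigma-T_c\partial\sigma .$$
Indeed, the right side is a reduced $j$-cycle in $H(c,\sigma)$. On simplices $\sigma\tau$ of $L*K$ of dimension at most $k$, put $T_c(\sigma\tau)=(T_c\sigma)\tau$. The identity $\partial T_c+T_c\partial=\mathrm{id}$ continues to hold. Given $\phi\in C^k(L*K;A)$, let $\psi_c=\phi\circ T_c\in C^{k-1}(L*K;A)$. Then
\begin{equation}\label{homotopy}
(\phi-d\psi_c)(s)=d\phi(T_cs).
\end{equation}

We now average over $c$. Since $L$ is regular, the number $q_w$ of chambers at Weyl distance $w$ from a given chamber depends only on $w$. Let $w_0$ be the longest element of $W$. Choose uniformly a type preserving isomorphism $\alpha$ from the Coxeter complex of $W$ onto an apartment of $L$. Such isomorphisms correspond bijectively to the pairs of opposite chambers $(\alpha(1),\alpha(w_0))$.

Any pair of chambers at Weyl distance $w$ equals $(\alpha(1),\alpha(w))$ for exactly $q_{w^{-1}w_0}$ choices of $\alpha$. So $(\alpha(1),\alpha(w))$ is uniformly distributed among these pairs. In particular, $\alpha(u)$ is a uniform chamber for each fixed $u\in W$. Choose $w$ independently of $\alpha$, with probability proportional to $q_w$. Then $c=\alpha(1)$ and $x=\alpha(w)$ are independent uniform chambers. Let $z$ be an independent random chamber of $K$.

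Fix a set $I$ of $k+1$ colours, and let $s=(x,z)_I$. Every simplex in $T_cs$ is a face of $(\alpha(u),z)$ for some $u\in W$. For each $u$, this chamber has a face in the support of $d\phi$ with probability at most $\|d\phi\|$. By \eqref{homotopy},
$$\Pr\big((\phi-d\psi_c)(s)\neq0\big)\leq|W|\,\|d\phi\| .$$
Summing over $I$ gives $\E_c\|\phi-d\psi_c\|\leq2^{N+1}|W|\,\|d\phi\|$, so some $c$ satisfies the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
We use the descent theorem of \cite{Opp18}. It concerns a weighted complex of dimension at least $2$ whose links of positive dimension, including the complex itself, are connected. It states that if the walks on all vertex links have second eigenvalue at most $\gamma'<1$, then the walk on the complex has second eigenvalue at most $\gamma'/(1-\gamma')$. By iteration, the walk on every link of $X$ of positive dimension has second eigenvalue at most
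$$\frac{\gamma}{1-(n-1)\gamma}\leq2\gamma .$$

For disjoint sets of colours $I,J,K$, put
$$e(I,J;K)=\|P_{K\cup J}P_{K\cup I}-P_K\| .$$
This is symmetric in $I$ and $J$, as one sees by taking adjoints. It is zero if $I$ or $J$ is empty.

Let $u\in X(K)$, and suppose that $X_u$ has $b\geq2$ colours, among them $i\neq j$. Let $f$ and $h$ be functions of mean zero on the vertices of $X_u$ of colours $i$ and $j$. Apply the eigenvalue bound to the function that equals $f$ on colour $i$, equals $\pm h$ on colour $j$, and is zero elsewhere. This gives
$$2|\E_u[fh]|\leq2\gamma(b-1)\big(\E_u[f^2]+\E_u[h^2]\big).$$
After rescaling $f$ and $h$, we get $|\E_u[fh]|\leq2n\gamma\sqrt{\E_u[f^2]\,\E_u[h^2]}$. Averaging over $u$ shows that $e(\{i\},\{j\};K)\leq2n\gamma$.

Next let $I=I'\sqcup\{i\}$. Since $P_{K\cup J}=P_{K\cup J}P_{K\cup I'\cup J}$, the triangle inequality gives
$$e(I,J;K)\leq e(\{i\},J;K\cup I')+e(I',J;K).$$
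By induction and symmetry, $e(I,J;K)\leq2n\gamma|I||J|\leq2n^3\gamma$. So $X$ is a $2n^3\gamma$-product.

Finally, each projection $P_I$ for $X^{*r}$ is the tensor product of $r$ such projections for $X$. Changing one tensor factor at a time shows that $X^{*r}$ is a $2rn^3\gamma$-product.
\end{proof}

\begin{thebibliography}{AMSW}
\bibitem[AB]{AB} P. Abramenko and K. S. Brown. \emph{Buildings: Theory and Applications}. Graduate Texts in Mathematics 248, Springer, 2008.
\bibitem[AMSW]{AMSW} S. Avvakumov, I. Mabillard, A. Skopenkov and U. Wagner. Eliminating higher-multiplicity intersections, III. Codimension 2. \emph{Israel J. Math.} 245, 2021.
\bibitem[BS]{BaS} U. Bader and R. Sauer. Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group. arXiv:2407.19783.
\bibitem[BFZ]{BFZ} P. V. M. Blagojevi\'c, F. Frick and G. M. Ziegler. Tverberg plus constraints. \emph{Bull. London Math. Soc.} 46, 2014.
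\bibitem[DD]{DD} Y. Dikstein and I. Dinur. Coboundary and cosystolic expansion without dependence on dimension or degree. arXiv:2304.01608.
\bibitem[EK]{EK} S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. \emph{Proc. 48th ACM STOC}, 2016.
\bibitem[FH]{FH} W. Feit and G. Higman. The nonexistence of certain generalized polygons. \emph{J. Algebra} 1, 1964.
\bibitem[Gar]{Gar} H. Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.} 97, 1973.
\bibitem[Gro]{Grom} M. Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem[GLL]{GLL} T. Gur, N. Lifshitz and S. Liu. Hypercontractivity on high dimensional expanders. \emph{Proc. 54th ACM STOC}, 2022.
\bibitem[HNS]{HNS} A. Hubard, C. S. Ndiaye and O. Sol\'e-Pi. Crossing numbers of simplicial complexes. arXiv:2610.21017.
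\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. \emph{Geom. Funct. Anal.} 26, 2016.
\bibitem[LMM]{LMM} A. Lubotzky, R. Meshulam and S. Mozes. Expansion of building-like complexes. \emph{Groups Geom. Dyn.} 10, 2016.
\bibitem[LSV]{LSV} A. Lubotzky, B. Samuels and U. Vishne. Explicit constructions of Ramanujan complexes of type $\widetilde A_d$. \emph{European J. Combin.} 26, 2005.
\bibitem[OAI]{OAI} OpenAI. Bounded-degree coboundary expanders in every dimension. Preprint, github.com/openai/math, September 2026.
\bibitem[Op1]{Opp15} I. Oppenheim. Isoperimetric inequalities and topological overlapping for quotients of affine buildings. arXiv preprint, 2015.
\bibitem[Op2]{Opp18} I. Oppenheim. Local spectral expansion approach to high dimensional expanders Part I: Descent of spectral gaps. \emph{Discrete Comput. Geom.} 59, 2018.
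\bibitem[Upf]{Upf} E. Upfal. Tolerating a linear number of faults in networks of bounded degree. \emph{Inform. and Comput.} 115, 1994.
\bibitem[Vol]{Vol} A. Yu. Volovikov. On the van Kampen--Flores theorem. \emph{Math. Notes} 59, 1996.
\bibitem[WW]{WW} U. Wagner and P. Wild. Coboundary expansion, equivariant overlap, and crossing numbers of simplicial complexes. \emph{Israel J. Math.} 256, 675--717, 2023.
\bibitem[Wil]{Wild} P. Wild. \emph{High-Dimensional Expansion and Crossing Numbers of Simplicial Complexes}. PhD thesis, Institute of Science and Technology Austria, 2022.
\end{thebibliography}

\end{document}
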